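\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{re}}\newcommand{\im}{\operatorname{im}}
\newcommand{\Os}{O^{*}}

\begin{document}

\title[Sturm's problem for polynomial systems]
{Sturm's problem for polynomial systems:\\ counting real solutions without writing the eliminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n$ integer equations in $n$ unknowns, of degrees $d_1,\dots,d_n$, with $D=d_1\cdots d_n$ distinct complex solutions. The usual exact way to count the real ones is to reduce to one variable. This produces an eliminant of about $D^2$ bits, and the published bounds for isolating its roots are of order $D^3$. We prove that the real solutions can be counted, and all complex solutions isolated, with $D^{5/3}$ bit operations times a polynomial in the size of the input. The bound holds in the worst case and involves no condition number. The algorithm is randomized, but its answer is always correct. The proof rests on the rarity of ill-conditioned solutions. Most solutions are reached by analytic continuation on a Riemann surface, with the work shared between its sheets. The others are recovered by rational extrapolation.
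\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Historical origins}

Sturm found in 1829 how to count the real roots of a polynomial exactly, and Cauchy soon did the same for complex roots. Eisermann \cite{Eis} has developed their method into a proof of the Fundamental Theorem of Algebra and has analysed the resulting algorithm. Two facts govern his analysis. The discriminant is a nonzero integer, which keeps the roots apart, and once they are separated Newton's method takes over. He asks how far the cost can be lowered, and he recalls that the next historical challenge was the passage to several variables.

For $n$ equations in $n$ unknowns the part of the degree is played by the B\'ezout number $D$. Since Hermite \cite{Her} and Kronecker, exact methods have gone through a quadratic form of rank $D$ or an eliminant of degree $D$. The coefficients of the eliminant have about $D$ bits each. It can be computed in time quadratic in $D$, which is its size \cite{GM,SS}, and the published bounds for isolating its roots are cubic in $D$; see \cite[\S1.3.2]{SS} and \cite{BS}. Numerical methods need no eliminant, but their cost is estimated in terms of a condition number, which can be exponential in $D$.

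This article gives a worst-case bound that is smaller than the size of the eliminant.

\subsection{Counting and locating solutions}

Let $f_1,\dots,f_n\in\ZZ[X_1,\dots,X_n]$ have degrees $d_1,\dots,d_n\ge1$, and put $D=d_1\cdots d_n$. We call the system $f$ \emph{regular} if it has exactly $D$ distinct solutions in $\CC^n$. For $n=1$ this means that $f$ is separable. The \emph{size} $N\ge2$ is a common bound for $n$, the degrees, the number of monomials and the bit length of the coefficients. We write $\Os(T)$ for a quantity bounded by $T\cdot N^{O(1)}$.

\begin{theorem}[counting and locating]\label{thm:main}
There is a randomized algorithm which, given a regular system $f$,
\begin{enumerate}
\item computes $D$ disjoint boxes in $\CC^n$, each containing one solution, and
\item determines which solutions are real,
\end{enumerate}
with an expected number of $\Os(D^{5/3})$ bit operations. Within the same bound it finds the sign, at every real solution, of a given integer polynomial $g$ of size at most $N$ that vanishes at no solution. The output is always correct.
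\end{theorem}

The expectation is over the coin tosses of the algorithm only. The theorem is of interest when $N=D^{o(1)}$, for instance for bounded degrees $d_i\ge 2$ and many unknowns. For $n$ quadratic equations it gives $\Os(3.175^n)$, whereas the eliminant costs $\Os(4^n)$ and the cited bounds for its roots are $\Os(8^n)$. Taking $g$ linear, we can count the real solutions in any rational box whose bounding hyperplanes contain no solution.

\begin{corollary}[positivity]\label{cor:pos}
Fix an even $d\ge4$. Let $P\in\ZZ[X_0,\dots,X_n]$ be a form of degree $d$ that defines a smooth complex hypersurface. Whether $P$ is nonnegative on $\RR^{n+1}$ can be decided with an expected number of $\Os\bigl((d-1)^{5n/3}\bigr)$ bit operations.
\end{corollary}

\begin{example}\label{ex}
Regular systems can be very badly conditioned. Consider
\[
x_1^2-4x_1+1=0,\quad x_{i+1}^2-4x_{i+1}+x_i^2=0\ \ (i<m),\quad y_j^2=\varepsilon x_m\ \ (j\le n-m),
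\]
with $\varepsilon=\pm1$. The $x_i$ are algebraic units, hence different from $0$ and $\pm2$, so there are $D=2^n$ distinct solutions. Choosing the smaller root at each step gives $0<x_m<2^{-2^{m-1}}$. Above this value lie $2^{n-m}$ solutions that agree to about $2^{m-2}$ bits. They are all real or all nonreal, according to $\varepsilon$.
\end{example}

\begin{remark}[lower bound]\label{rem:seth}
Let $\varphi(x)$ be the number of clauses of a $k$-CNF formula violated by $x\in\{0,1\}^m$, with $k$ even. The system $x_i^2=x_i$, $2y^k+2\varphi(x)=1$ is regular with $D=k2^m$, and it has two real solutions for each satisfying assignment. Under the randomized strong exponential time hypothesis \cite{IP}, the exponent $5/3$ therefore cannot be replaced by a number less than $1$.
\end{remark}

\subsection{The method}

We deform $f$ in a family with parameter $t$ and let $t$ tend to $0$. For a given precision $p$, the proof establishes three facts.
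\begin{itemize}
\item \emph{Rarity.} Only $\Os(D/p)$ solutions need more than $p$ bits, and only $\Os(D/p)$ branch points of the family satisfy $|t|\le e^{-p}$. The first bound is sharp by Example~\ref{ex}.
\item \emph{Descent.} All solutions can be followed down to $|t|=e^{-2p}$ with $\Os(Dp)$ bit operations. This settles all but $\Os(D/p)$ of them.
\item \emph{Extrapolation.} The remaining solutions can be carried to $t=0$ in a single step, with $\Os(D^3/p^2)$ bit operations.
\end{itemize}
The two costs balance at $p=D^{2/3}$.

\subsection{How this article is organized}

Sections \ref{sec:rare}, \ref{sec:descent} and \ref{sec:extra} prove these three facts in turn. Section \ref{sec:proof} certifies the output, completes the proofs, and says what is left open. Section \ref{sec:hist} discusses earlier work.

\section{The rarity of ill-conditioned solutions}\label{sec:rare}

\subsection{Conventions}

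We count bit operations on a random access machine and assume $D\ge2$. The letters $K_0,K_1,K_2$ denote fixed, sufficiently large polynomials in $N$. All implied polynomials are effective. Since $\log D\le N^2$, logarithmic factors disappear into $\Os$. The norm $\|\cdot\|$ of a vector, matrix, polynomial or power series is the sum of the absolute values of all its coefficients. It is submultiplicative.

Let $F_1,\dots,F_n\in\ZZ[X_0,\dots,X_n]$ be the homogenized equations. By the refined B\'ezout theorem \cite[\S12.3]{Ful}, the $D$ solutions of a regular system are simple, and $F$ has no other zeros in $\PP^n$.

\subsection{Resultants}

The resultant of $n+1$ forms $P_i$ of degrees $e_i\ge1$ is an integer polynomial in their coefficients, of total degree $\sum_i\prod_{j\ne i}e_j$. It vanishes exactly when the forms have a common zero in $\PP^n$, and it equals $1$ for $P_i=X_i^{e_i}$. If $n$ forms $P$ have only simple zeros, and a linear form $\lambda$ vanishes at none of them, then Poisson's formula reads
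\begin{equation}\label{eq:poisson}
\Res(P,Q)=\Res(P,\lambda)^{\deg Q}\prod_{P(X)=0}\frac{Q(X)}{\lambda(X)^{\deg Q}} .
\end{equation}
For these facts see \cite[chap.\,3]{CLO}.

\begin{lemma}\label{lem:res}
If $\|P_i\|\le M$ for all $i$, then $|\Res(P_0,\dots,P_n)|\le(M+2)^{\delta}$, where $\delta$ is the total degree of the resultant.
\end{lemma}

\begin{proof}
Let $\phi(\tau)$ be the resultant of the forms $X_i^{e_i}+\tau(P_i-X_i^{e_i})$. For $|\tau|<1/(M+1)$ they have no common zero, as one sees by looking at a coordinate of largest modulus. Since $\phi(0)=1$, we have $|\phi(1)|=\prod|1-1/\tau_j|\le(M+2)^\delta$, the product being over the roots $\tau_j$ of $\phi$.
\end{proof}

\subsection{A random homotopy}

Choose numbers $a_{ij}$, and the coefficients of two linear forms $\ell,\mu$ on $\CC^{n+1}$, uniformly in the square $[0,1]+i[0,1]$. Choose $\zeta$ uniformly on the unit circle. All choices are independent, and their digits are generated when needed. Put
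\[
H_i(t,X)=F_i(X)+t\sum_{j=0}^n a_{ij}X_j^{d_i}+t^2\bigl(X_i^{d_i}-X_0^{d_i}\bigr)\qquad(1\le i\le n).
\]
We work in the affine chart $\ell=1$ and write
\[
E(t,x)=\bigl(H(t,x),\,\ell(x)-1\bigr),\quad J=\det\partial_xE,\quad Z_t=\{x\in\CC^{n+1}\mid E(t,x)=0\}.
\]
Thus $J$ is a form of degree $\sigma=\sum(d_i-1)\ge1$ in $x$. We set $t_s=\zeta e^{-s}$ and call $s$ the \emph{depth}. Real depths describe a ray in the $t$-plane.

Let $X$ be a zero of $H_t=H(t,\cdot)$ with $X_j=1$, and let $m_j$ be the maximal minor of $\partial_XH$ that omits column $j$. The zero is simple if and only if $m_j\ne0$. By Euler's identity $X$ lies in the kernel of $\partial_XH$. Hence for every linear form $\lambda$
\begin{equation}\label{eq:euler}
\det\binom{\partial_XH}{\lambda}=\pm\, m_j\,\lambda(X),
\end{equation}
with a sign independent of $\lambda$. In particular $J=\pm m_j\,\ell(X)$.

Let $C\subset\CC^*\times\PP^n$ be the set defined by $H=0$. We call a point of $C$ \emph{special} if the form
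\[
S=J\cdot\prod_{j=0}^n(\ell^2-X_j^2)
\]
vanishes there. A point that is not special is a simple zero $x\in Z_t$ with all $x_j\neq\pm1$. We put
\[
R(t)=\Res(H_t,\ell),\qquad \Delta(t)=\Res(H_t,S_t).
\]
These polynomials have degree $\Os(D)$. If $\Delta(t)\ne0$, then $Z_t$ consists of $D$ simple zeros.

\begin{lemma}[general position]\label{lem:gp}
There are $K_0$ and a power of two $\eta\in[e^{-K_0},1]$ such that the following hold with probability at least $1/2$.
\begin{enumerate}
\renewcommand{\theenumi}{G\arabic{enumi}}
\item\label{G1} The differential of $H$ has rank $n$ at every point of $C$.
\item\label{G2} The set $Z_0$ has $D$ points. They satisfy $\|x\|\le e^{K_0}$ and $|1\pm x_j|\ge e^{-K_0}$.
\item\label{G3} We have $\Delta(t_s)\ne0$ whenever $|\im s|<\eta$.
\item\label{G4} For $s\in\frac{\eta}{16}\ZZ$ and $x\in Z_{t_s}$, both $\|x\|$ and $|J(t_s,x)|^{-1}$ are at most $e^{K_0(1+|s|)}$.
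\item\label{G5} For the same $s$ and $x,x'\in Z_{t_s}$ we have $|\re\mu(x-x')|\ge e^{-K_0(1+|s|)}\|x-x'\|$. The same holds on $Z_0$ with the factor $e^{-K_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the chart $X_j=1$, with remaining coordinates $x'$, and for $t\ne0$, the equations $H=0$ take the form $\Phi(t,x')=(a_{1j},\dots,a_{nj})$, where $\Phi$ does not involve this column. By Sard's theorem \eqref{G1} holds almost surely.

For a fixed vector $X$ whose largest coordinate has modulus $1$, and a fixed $c\in\CC$, the probability that $|\ell(X)-c|\le\delta$ is at most $\pi\delta^2$. Applied to the zeros of $F$, this gives \eqref{G2}. It also shows that $\Delta(0)\ne0$ almost surely. The polynomial $\Delta$ does not depend on $\zeta$, so \eqref{G3} fails with probability at most $\eta\deg\Delta$. This fixes $\eta$.

Now fix $t=t_s$. The Jacobian of $\Phi(t,\cdot)$ is $\pm m_j/t^n$. So the part of the unit polydisk where $|m_j|\le\delta|t|^n$ has an image of volume at most $\pi^n\delta^2$. Except with probability $(n+1)\pi^n\delta^2+\pi D\delta^2$, every zero $X$ of $H_t$, normalized so that its largest coordinate is $X_j=1$, therefore satisfies $|m_j|>\delta|t|^n$ and $|\ell(X)|>\delta$. The point $x=X/\ell(X)$ has $J(t,x)=\pm m_j\,\ell(X)^{1-\sigma}$, and $|\ell(X)|\le2n+2$. Finally, for a fixed $v\ne0$ the probability that $|\re\mu(v)|\le\delta\|v\|$ is $O(n\delta)$. We take $\delta=e^{-K-|s|}$, with $K$ a large polynomial in $N$, and sum over all $s$ and all pairs of points. This gives \eqref{G4} and \eqref{G5}.
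\end{proof}

We assume \eqref{G1}--\eqref{G5} until Section \ref{sec:proof}.

\subsection{The aggregate bounds}

\begin{proposition}\label{prop:agg}
We have $\bigl|\log|R(0)|\bigr|=\Os(D)$ and
\[
\sum_{x\in Z_0}\log^+\frac1{|J(0,x)|}=\Os(D).
\]
The same holds with $J$ replaced by any integer form $G$ of size $\Os(1)$ that has no zero in $Z_0$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:res} bounds $|R(0)|$ from above. Let $\lambda$ be a linear form with indeterminate coefficients, and let $J_\lambda$ be the determinant in \eqref{eq:euler} at $t=0$. On $Z_0$ we have $J_\lambda(x)=\lambda(x)J(0,x)$. By \eqref{eq:poisson},
\[
\Res(F,\lambda)=R(0)\prod_{x\in Z_0}\lambda(x),\qquad \Res(F,J_\lambda)=R(0)^\sigma\prod_{x\in Z_0}J(0,x)\lambda(x).
\]
Both are nonzero integer polynomials in the coefficients of $\lambda$, so they have norm at least $1$. The norm of $\prod\lambda(x)$ is at most $e^{K_0D}$. This gives the lower bound $e^{-\Os(D)}$ for $|R(0)|$ and for $\prod|J(0,x)|$. Each factor $|J(0,x)|$ is at most $e^{\Os(1)}$, and the claim follows. For $G$, use the nonzero integer $\Res(F,G)$.
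\end{proof}

By \eqref{G1}, $C$ is a smooth curve. Let $C'$ be the union of its components on which $t$ is not constant. Then $t\colon C'\to\CC^*$ is a branched covering of degree $D$. We write $e_w$ for its ramification index at $w$.

\begin{proposition}\label{prop:special}
The sum of $e_w$ over all special points $w\in C'$ is $\Os(D)$. For $p\ge1$, the sum over those with $|t(w)|\le e^{-p}$ is $\Os(D/p)$.
\end{proposition}

\begin{proof}
By \eqref{eq:poisson}, \eqref{G2} and Proposition \ref{prop:agg} we have $|\Delta(0)|\ge e^{-\Os(D)}$. By Lemma \ref{lem:res} we have $|\Delta|\le e^{\Os(D)}$ on the unit circle. Jensen's formula shows that $\Delta$ has $\Os(D/p)$ roots with $|t|\le e^{-p}$. It remains to prove that the special points over any $t^*\neq0$ satisfy $\sum e_w\le2\ord_{t^*}\Delta$.

In a chart $X_j=1$, the signed maximal minors of the differential of $H$ form a nowhere vanishing tangent field of $C$. Its $t$-component is $\pm m_j$. Hence $\ord_wm_j=e_w-1$, and at a special point $\ord_wS\ge\max(1,e_w-1)\ge e_w/2$. Choose $\lambda$ that vanishes at no point of $C'$ over $t^*$, and apply \eqref{eq:poisson} to $\Delta(t)$ for $t$ near $t^*$. The first factor is a polynomial in $t$, and the product vanishes to order $\sum\ord_wS$.
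\end{proof}

\section{Descent}\label{sec:descent}

\subsection{Newton's method}

We need two standard facts in a crude form. In both, the logarithms of all parameters are understood to be $\Os(1)$.

\begin{lemma}[points]\label{lem:newton}
There is $K_1$ with the following property. Let $q\ge1$, and suppose that $|t|$, $\|y\|$ and $|J(t,y)|^{-1}$ are at most $e^q$ and that $\|E(t,y)\|\le e^{-3K_1q}$. Then $Z_t$ has exactly one point $x$ within $e^{-K_1q}$ of $y$. It satisfies
\[
\|x-y\|\le e^{K_1q}\|E(t,y)\|,\qquad |J(t,x)/J(t,y)-1|\le\tfrac14 .
\]
It depends holomorphically on $(t,y)$, and $b$ bits of it can be computed with $\Os(b+q)$ bit operations.
\end{lemma}

\begin{proof}
The matrix $Y=\partial_xE(t,y)^{-1}$ has norm $e^{\Os(q)}$, and so have the first two derivatives of $E$ and $J$ on the unit ball around $y$. For large $K_1$ the map $x\mapsto x-YE(t,x)$ is thus a contraction of the ball of radius $e^{-K_1q}$ into itself, with ratio $1/2$. Newton's iteration from $y$ converges quadratically to its fixed point.
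\end{proof}

Taking $y\in Z_t$ gives a lower bound for the distance from $y$ to the other points of $Z_t$. We shall also use \emph{uniqueness of continuation}: two continuous families of simple zeros over a connected set of parameters agree everywhere if they agree at one point.

\begin{lemma}[series]\label{lem:series}
Let $t(w)$ and $x(w)$ be power series with $E(t,x)=0$. Suppose that $t$, $x$ and $B=\partial_xE(t,x)^{-1}$ have norm at most $e^Q$, with $Q\ge 1$. From $t(w)$ and $x(0)$, the first $M$ coefficients of $x$ and $B$ can be computed to $b$ bits with $\Os(M(b+Q))$ bit operations.
\end{lemma}

\begin{proof}
Iterate $x\leftarrow x-BE(t,x)$ and $B\leftarrow2B-B\,\partial_xE(t,x)B$, doubling the order of truncation each time. In exact arithmetic the iterates are truncations of the true series. The whole computation consists of $\Os(1)$ ring operations on polynomials of norm $e^{\Os(Q)}$. It therefore magnifies errors by at most $e^{\Os(Q)}$, and $b+\Os(Q)$ bits of working precision suffice. Products are computed by fast integer multiplication.
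\end{proof}

\subsection{Active and retired sheets}

Write $U_p$ for the disk $|t|\le e^{-p}$.

\begin{lemma}\label{lem:retire}
There is $K_2$ with the following property. Let $p\ge K_2$ and $q=p/K_2$. Suppose that $t'\in U_p$ and $y\in Z_{t'}$, and that $\|y\|$ and $|J(t',y)|^{-1}$ are at most $2e^q$. Then $y$ extends to a holomorphic section $x(t)\in Z_t$ over $U_p$, along which $\|x\|$ and $|J|$ stay within a factor $2$ of their values at $y$. Newton's iteration from $y$ computes $x(0)$.
\end{lemma}

\begin{proof}
As $t$ ranges over $U_p$, the values $E(t,y)$ and $J(t,y)$ vary by at most $e^{-p+\Os(q)}$. For large $K_2$, Lemma \ref{lem:newton} applies to every $(t,y)$, with $3q$ in place of $q$. Note that $\|y\|\ge1/2$ because $\ell(y)=1$.
\end{proof}

Let $p_0=\Os(1)$ be a large power of two, with $p_0\ge1024$ and $p_0\ge K_2(K_0+2)$. At depth $-p_0$ the system $t^{-2}H$ is a tiny perturbation of $X_i^{d_i}-X_0^{d_i}$. Newton's method in the chart $X_0=1$, started at the $D$ tuples of roots of unity, gives all its zeros. We declare these \emph{active}.

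The algorithm now runs through the \emph{stages} $p=p_0,2p_0,4p_0,\dots$. Stage $p$ has two parts.
\begin{enumerate}
\item \emph{Transport.} Continue the active points along the ray to depth $2p$. They start at depth $p$, or at depth $-p$ in the first stage.
\item \emph{Retirement.} Let $q=p/K_2$. Retire each active point $y$ for which $\max(\|y\|,|J|^{-1})$ is at most $e^q$, and none for which it exceeds $2e^q$. For each retired point compute the point $x(0)\in Z_0$ of Lemma \ref{lem:retire}.
\end{enumerate}
After stage $p$ all retired sections are defined over $U_p$, and they are disjoint by uniqueness of continuation. For $t\in U_p$ we call the other points of $Z_t$ active. Continuation through simple zeros over $U_p$ takes active points to active points.

\begin{theorem}[descent]\label{thm:descent}
Stage $p$ can be carried out with $\Os(Dp)$ bit operations. It leaves $\Os(D/p)$ active points.
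\end{theorem}

The second assertion is immediate. Let $x\in Z_0$ satisfy $|J(0,x)|^{-1}\le e^q/2$. By \eqref{G2} also $\|x\|\le e^q/2$. The section through $x$ given by Lemma \ref{lem:retire} is therefore retired in stage $p$ at the latest. By Proposition \ref{prop:agg}, only $\Os(D/p)$ points of $Z_0$ fail the inequality.

The rest of this section implements the transport. We fix $p$. Throughout the stage there are $k=\Os(D/p)$ active points at each real depth; in the first stage this holds because $p_0=\Os(1)$. Following each of them separately could take $p$ steps of cost $p^2$, which is too much by a factor $p$.

\subsection{Certified disks}

All points that we store lie at depths $s\in\frac\eta{16}\ZZ$ with $|s|\le3p$. They are stored with error at most $e^{-b}$, where $b=\Os(p)$. By \eqref{G4}, \eqref{G5} and Lemma \ref{lem:newton} we can choose $b$ so that a stored point can be refined at will, and so that the key $(s,\re\mu(x))$ decides whether two stored points are equal.

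For a point $z=(t_s,x)$ over the ray, write $z[h]=(t_{s+h},x(h))$ for its analytic continuation, with $h\in\CC$. Let $\rho(z)$ be the largest radius, not exceeding $p/4$, such that $z[h]$ exists and is not special for $|h|<\rho(z)$. By \eqref{G3} we have $\rho(z)\ge\eta$, and for $|h|<\rho(z)$ clearly
\begin{equation}\label{eq:lip}
\rho(z[h])\ge\rho(z)-|h| .
\end{equation}

\begin{lemma}\label{lem:disk}
Given a stored point $z$ with $|s|\le2p$, we can compute with $\Os(p^2)$ bit operations a power of two $r$, with $\rho(z)/16<r\le p/4$, and a polynomial $y(w)$ of degree $\Os(p)$ and norm $e^{\Os(p)}$, such that $z$ continues through simple zeros over $|h|\le r$ and $\|x(rw)-y(w)\|\le e^{-b-1}$ for $|w|\le1$.
\end{lemma}

\begin{proof}
Put $\rho=\rho(z)$. On $|h|<\rho$ each coordinate $x_j(h)$ omits the values $\pm1$. Schottky's theorem \cite{Ahl} says that such a function satisfies $\log^+|x_j(h)|=O(1+\log^+|x_j(0)|)$ on the disk of half the radius. By \eqref{G4}, both $\|x\|$ and $|J|$ are thus at most $e^{A}$ on that disk, with $A=\Os(p)$. The function $A-\log|J|$ is harmonic and nonnegative there, and it is $\Os(p)$ at the centre. By Harnack's inequality $|J|^{-1}\le e^{\Os(p)}$ for $|h|\le\rho/4$.

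Suppose that $r\le\rho/8$. Then $t(w)=t_{s+rw}$, $x(rw)$ and the inverse Jacobian matrix $B(w)$ are holomorphic and bounded by $e^{\Os(p)}$ on $|w|\le2$. So there is an explicit $Q=\Os(p)$ such that their series have norm at most $e^Q$, and their tails beyond order $M$ have norm at most $2^{-M}e^Q$. Let $b'=\Os(p)$ be given. With a suitable order and precision $\Os(p)$, Lemma \ref{lem:series} produces polynomials $y$ and $Y$ such that
\begin{gather*}
\|y\|,\ \|Y\|\le2e^Q,\qquad \|I-Y\,\partial_xE(t,y)\|\le\tfrac12,\\
\|E(t,y)\|\le e^{-b'},\qquad \|y(0)-x(0)\|\le e^{-b'} ,
\end{gather*}
with room to spare. These inequalities can be checked at the same cost $\Os(p^2)$, by truncating the exponential series $t(w)$.

For an arbitrary $r\le p/4$ we run the same computation, abandon it if a number exceeds its expected bound, and check the inequalities. If they hold, then $|J(t(w),y(w))|^{-1}\le e^{\Os(Q)}$ for all $|w|\le1$. For $b'$ large enough, Lemma \ref{lem:newton} applies at each such $w$. It gives a holomorphic family of simple zeros within $e^{-b-1}$ of $y(w)$, and this family passes through $z$.

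We try $r=p/4,p/8,\dots$ and stop at the first success. There are $\Os(1)$ trials, and we stop with $r>\rho/16$.
\end{proof}

\subsection{Sharing disks between sheets}

A \emph{grid point} is an active point at integer depth. If $z$ is a grid point, then so is $z[\alpha+2\pi i\beta]$ for integers $\alpha,\beta$. For $\beta\ne0$ it may lie on another path, so one disk can serve many paths. We put
\[
\Gamma(z,m)=\{\,z[\alpha+2\pi i\beta]\mid \alpha,\beta\in\ZZ,\ |\alpha|,|\beta|\le m\,\}.
\]

We keep a table of pairs $(z,z[1])$ of grid points in a balanced search tree, which is empty at first. The $k$ paths are treated one after the other. While the current point $z$ has depth less than $2p$, we do the following.
\begin{enumerate}
\item If $z$ is in the table, replace it by $z[1]$.
\item Otherwise call $z$ a \emph{centre}, and apply Lemma \ref{lem:disk} to get a radius $r=r(z)$. If $z$ is a grid point and $r\ge16$, enter all points of $\Gamma(z,r/8)$ in the table, with their successors. In any case replace $z$ by $z[h]$, where $h$ is the smaller of $r$ and the distance to the next integer depth.
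\end{enumerate}
All the points just named lie in the certified disk, since $\frac r8\sqrt{1+4\pi^2}+1<r$ for $r\ge16$. All depths are multiples of $\eta/16$. We call a centre \emph{large} if it is a grid point with $r\ge16$. By construction,
\begin{equation}\label{eq:star}
\text{if $z$ is a large centre, then no later centre lies in $\Gamma(z,r(z)/8)$.}
\end{equation}

\begin{lemma}\label{lem:boxes}
The sum of $\#\Gamma(z,r(z)/8)$ over all large centres is $\Os(D)$.
\end{lemma}

\begin{proof}
Consider the large centres with a given radius $r$. The sets $\Gamma(z,r/16)$ are disjoint. Indeed, if $z[h]=z'[h']$ is a common point and $z'$ is the later centre, then uniqueness of continuation gives $z'=z[h-h']\in\Gamma(z,r/8)$, contrary to \eqref{eq:star}. These sets consist of grid points at no more than $4p$ different depths. So together they have at most $4pk=\Os(D)$ elements.

By uniqueness of continuation again, whether $z[\alpha+2\pi i\beta]=z[\alpha+2\pi i\beta']$ holds within $\Gamma(z,r/8)$ depends only on $\beta-\beta'$. Let $e$ be the least positive difference for which it holds, or $\infty$ if there is none. Then $\#\Gamma(z,m)=(2m+1)\min(e,2m+1)$ for integers $m\le r/8$. Hence $\#\Gamma(z,r/8)\le4\,\#\Gamma(z,r/16)$. Finally, there are only $O(\log p)$ radii $r\ge 16$.
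\end{proof}

\begin{lemma}\label{lem:centres}
There are $\Os(D/p)$ centres.
\end{lemma}

\begin{proof}
First, every centre $z$ with $\rho(z)\ge256$ is large. Its radius exceeds $16$. If it were not a grid point, it would have been reached from a centre $z'$ by a step of length $r(z')<1$. Then $\rho(z')<16$, contrary to \eqref{eq:lip}.

\emph{Centres with $\rho(z)=p/4$.} These are large, and $\#\Gamma(z,r/8)\ge r/4>p/256$. By Lemma \ref{lem:boxes} there are $\Os(D/p)$ of them.

\emph{Labels.} Let $\rho=\rho(z)<p/4$. Along every radius of the disk $|h|<\rho$ the point $z[h]$ has a limit in $C'$. If no limit were special, then $\rho$ could be increased. So there is $h^*$ with $|h^*|=\rho$ at which the limit is a special point $w$. Choose a local coordinate $v$ at $w$, once and for all, such that $t=t(w)\exp(-v^{e_w})$. The radius from $h^*$ to $0$ lifts to a path that leaves $w$ with constant $\arg v$. Put $\theta=e_w\arg v\in[0,2\pi e_w[$. The triple $(w,\theta,\rho)$ determines $z$. We give $z$ the \emph{label}
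\[
\bigl(w,\ \lfloor200\,\theta\rfloor,\ \lfloor200\log\rho\rfloor\bigr).
\]
We have $\eta\le\rho\le p$, and $|t(w)|\le e^{-p/2}$ except in the first stage. By Proposition \ref{prop:special} there are $\Os(D/p)$ labels.

Let $z'$ have the triple $(w,\theta',\rho')$ and the same label as $z$. Put
\[
h=h^*-h^*(\rho'/\rho)\,e^{i(\theta'-\theta)},\qquad\text{so that}\qquad|h|\le\rho\,(e^{\sqrt2/200}-1)<\rho/128 .
\]
The triangle with vertices $h^*,0,h$ lies in the open disk, apart from the vertex $h^*$. Near that vertex the continuation of $z$ is given by a continuous branch of $v$. So the segment from $h^*$ to $h$, which has length $\rho'$, lifts to the path that leaves $w$ at the angle $\theta'$. Therefore $z'=z[h]$.

\emph{Centres with $256\le\rho(z)<p/4$.} If two of them had the same label, the later one would be $z[h]$ with $h\in\ZZ+2\pi i\ZZ$ and $|h|<\rho/128<r(z)/8$. This contradicts \eqref{eq:star}.

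\emph{Centres with $\rho(z)<256$.} Any centre with the same label as $z$ is $z[h]$ with $|h|<\rho/128<2$. It lies over the ray, so $h$ is real. All these centres thus lie on the path through $z$, in an interval of depths of length $\rho/64<4$. By \eqref{eq:lip}, every centre in this part of the path has radius greater than $\rho/64$. Hence every point visited there, except the first, has integer depth. So at most five centres have this label.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
By Lemmas \ref{lem:disk} and \ref{lem:centres} the disks cost $\Os(Dp)$ in all.

A polynomial of degree $M$ and norm at most $2^\tau$ can be evaluated to $b$ bits at $M$ points of the unit disk with $\tilde O(M(M+\tau+b))$ bit operations; see \cite{Kir} or \cite[Thm.\,9]{KS}. At a large centre we first evaluate $y$ at the points with $\alpha=0$ and find the period $e$. We then evaluate it only at the distinct points of $\Gamma(z,r/8)$ and their successors. This costs $\Os(p^2+p\,\#\Gamma(z,r/8))$, and $\Os(Dp)$ in all by Lemmas \ref{lem:boxes} and \ref{lem:centres}.

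There are $\Os(D)$ insertions and searches in the table, each of cost $\Os(p)$. Retirement costs $\Os(kp)$.
\end{proof}

\section{Extrapolation}\label{sec:extra}

The sheets that are still active after stage $p$ may branch inside $U_p$, at depths up to about $D$. Their symmetric functions do not branch, but they have poles whose positions we do not know.

\subsection{Rational extrapolation}

\begin{lemma}\label{lem:pade}
Let $a$ and $c$ be holomorphic and bounded by $e^L$ on the closed unit disk, with $L\ge1$ and $a(0)\ne0$, and put $\varphi=c/a$. Let $0<|z_*|\le1/2$ and $|a(z_*)|\ge e^{-L}$. Let $m$ be a power of two such that
\[
\delta=50\,e^{4L}|z_*|^{m/2}\le1 .
\]
Suppose that the first $m$ Taylor coefficients of $\varphi$ at $0$ are bounded by $e^{L'}$, with $L'\ge1$. Then $\varphi(z_*)$ can be computed with error at most $\delta$ from $P$ bits of these coefficients and of $z_*$, with $\tilde O(mP)$ bit operations, where $P=O(L+L'+m\log(1/|z_*|))$.
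\end{lemma}

\begin{proof}
An \emph{elementary factor} is a matrix $I-\Pi+z\Pi$, where $\Pi$ is an orthogonal projection of rank one in $\CC^2$. It is unitary for $|z|=1$ and has determinant $z$. So a product $\Theta$ of $m$ elementary factors has determinant $z^m$, and multiplication by $\Theta$ preserves the $L^2$-norm $\|\cdot\|_2$ on the unit circle.

Given a row vector $v$ of two polynomials, we construct such a product with $v\Theta\equiv0\bmod z^m$. For $m=1$, let $\Pi$ project onto the line spanned by $v(0)^*$, or onto any line if $v(0)=0$. For $m>1$, construct $\Theta_1$ for $v$ and the order $m/2$, and write $v\Theta_1\equiv z^{m/2}v'\bmod z^m$. Then construct $\Theta_2$ for $v'$ and the order $m/2$, and put $\Theta=\Theta_1\Theta_2$.

We carry this out with rounding to $P$ bits, at cost $\tilde O(mP)$. Let $\Theta$ now denote the exact product of the exact elementary factors belonging to the rounded vectors that reach the case $m=1$. Since all factors are unitary on the circle, the error of a computed product is at most tripled at each level of the recursion, apart from fresh rounding. So it is $m^{O(1)}2^{-P}$ on the circle. The residuals $\|v\Theta\bmod z^m\|_2$ of the two halves, and the error in $v'$, simply add. Hence the final residual is at most $m^{O(1)}2^{-P}(1+\|v\|_2)$.

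We apply this to $v=(\varphi\bmod z^m,\,-1)$, with $P$ so large that the residual is at most $|z_*|^m$. The vector function $(c,-a)\Theta=a\cdot(\varphi,-1)\Theta$ is holomorphic and bounded by $2e^L$ on the disk. Its first $m$ Taylor coefficients are at most $e^L|z_*|^m$. So its value at $z_*$ is at most $6e^L|z_*|^m$.

Since $\det\Theta(z_*)=z_*^m$, one column of $\Theta(z_*)$ has euclidean length at least $|z_*|^{m/2}$. We select a column of at least half this length, and denote by $(\beta,\gamma)$ its multiple of length $1$. Then
\[
|\varphi(z_*)\beta-\gamma|\le12\,e^{2L}|z_*|^{m/2}\le\tfrac12 .
\]
As $|\varphi(z_*)|\le e^{2L}$ and $|\beta|+|\gamma|\ge1$, this forces $|\beta|\ge e^{-2L}/4$. Therefore $|\varphi(z_*)-\gamma/\beta|\le48\,e^{4L}|z_*|^{m/2}$. We obtain $\gamma/\beta$ with ample accuracy by Horner's rule.
\end{proof}

\subsection{The eliminant of the active sheets}

\begin{theorem}[extrapolation]\label{thm:extra}
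Let $p=\Os(D)$. After stage $p$, all active points of $Z_0$ can be computed to any prescribed precision of $\Os(D)$ bits with $\Os(D^3/p^2)$ bit operations.
\end{theorem}

\begin{proof}
For $t\in U_p$ with $\Delta(t)\ne0$, let $A_t\subset Z_t$ be the set of active points. It has $k=\Os(D/p)$ elements, and we may assume $k\ge1$. Put
\[
\chi(u)=\prod_{x\in A_t}\bigl(u-\mu(x)\bigr),\qquad
\psi_j(u)=\sum_{x\in A_t}x_j\prod_{x'\in A_t\setminus\{x\}}\bigl(u-\mu(x')\bigr)\quad(0\le j\le n).
\]
Let $\varphi(t)$ be any coefficient of these polynomials. It is single-valued and holomorphic where $\Delta\ne0$.

\emph{The function $R\varphi$ is bounded.} We have $\Res(H_t,\lambda)=R(t)\prod_{x\in Z_t}\lambda(x)$. Average the logarithm of the modulus over the torus $|\lambda_j|=1$. By Jensen's formula the average of $\log|\lambda(x)|$ is at least $\log\max_j|x_j|$. Moreover $\max_j|x_j|\ge1/(2n+2)$, because $\ell(x)=1$. With Lemma \ref{lem:res} we obtain
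\[
|R(t)\varphi(t)|\le k\,|R(t)|\prod_{x\in Z_t}(1+2\|x\|)\le e^{L},\qquad L=\Os(D).
\]
So $R\varphi$ extends holomorphically over the interior of $U_p$. Increasing $L$, we also have $|R|\le e^L$ on $U_p$ and, by Proposition \ref{prop:agg}, $|R(0)|\ge e^{-L}$.

Substitute $t=t_{2p}+\frac12e^{-p}z$. The closed unit disk is mapped into the interior of $U_p$, and $t=0$ corresponds to a point $z_*$ with $|z_*|=2e^{-p}$. By \eqref{G3} we have $R(t_{2p})\neq0$. Lemma \ref{lem:pade}, with $a=R$ and $c=R\varphi$, gives $\varphi(0)$ to any prescribed $\Os(D)$ bits from $m=\Os(D/p)$ Taylor coefficients in $z$. The polynomial $R$ is never computed.

\emph{The Taylor coefficients.} By \eqref{G4} and Lemma \ref{lem:newton}, each of the $k$ known points over $t_{2p}$ continues over $|z|\le2e^{-Q}$, for some $Q=\Os(p)$, and there $x$ and the inverse Jacobian matrix are bounded by $e^{\Os(p)}$. Lemma \ref{lem:series}, in the variable $w=e^Qz$, gives $m$ terms of all $k$ series to $\Os(D)$ bits at cost $\Os(kmD)$.

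We form $\chi$ and the $\psi_j$ modulo $w^m$ by a balanced product tree, combining $(\chi,\psi_j)$ and $(\tilde\chi,\tilde\psi_j)$ into $(\chi\tilde\chi,\ \chi\tilde\psi_j+\tilde\chi\psi_j)$. There are $O(\log k)$ levels, and all norms are $e^{\Os(kp)}=e^{\Os(D)}$. Returning to the variable $z$ multiplies coefficients by at most $e^{mQ}=e^{\Os(D)}$. So a working precision of $\Os(D)$ bits suffices, we may take $L'=\Os(D)$, and the cost is again $\Os(kmD)$. The $(n+2)k$ applications of Lemma \ref{lem:pade} have $P=\Os(D)$ and the same total cost.

\emph{The solutions.} We now know $\chi$ and the $\psi_j$ at $t=0$. The roots $\mu(x)$ of $\chi$ are bounded by $e^{\Os(1)}$. By Lemma \ref{lem:newton} and \eqref{G5}, distinct points $x,x'\in Z_0$ satisfy
\[
\log\frac1{|\mu(x)-\mu(x')|}\le\Os\Bigl(1+\log^+\frac1{|J(0,x')|}\Bigr).
\]
Summing over $x'$ and using Proposition \ref{prop:agg}, we see that all distances between roots, and all values $|\chi'(\mu(x))|$, are at least $e^{-\Os(D)}$.

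Sch\"onhage's algorithm \cite{Sch} finds $k$ linear polynomials whose product differs from a given polynomial of degree $k$ by at most $2^{-b}$ times its norm, with $\tilde O(k^3+k^2b)$ bit operations. We apply it with $b=\Os(D)$. By Rouch\'e's theorem on small circles around the $\mu(x)$, the zeros of these factors approximate the roots of $\chi$, one each, within $2^{-b}e^{\Os(D)}$. Finally
\[
x_j=\psi_j(\mu(x))/\chi'(\mu(x)),
\]
and we evaluate this by Horner's rule, losing a further $\Os(D)$ bits. These last steps cost $\Os(k^2D)$. Both $kmD$ and $k^2D$ are $\Os(D^3/p^2)$.
\end{proof}

\section{Counting real solutions}\label{sec:proof}

\subsection{Certification}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We make the random choices, run the stages up to the first $p\ge D^{2/3}$, and then extrapolate. If \eqref{G1}--\eqref{G5} hold, Theorems \ref{thm:descent} and \ref{thm:extra} give approximations to all points of $Z_0$ at cost
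\[
\Os(Dp)+\Os(D^3/p^2)=\Os(D^{5/3}).
\]

We now verify the result by tests whose validity does not depend on \eqref{G1}--\eqref{G5}. For each approximation $y$ we check that $\|y\|\le2e^{K_0}$. We choose an integer $q_y\ge1$, within $2$ of the least possible, such that $\|y\|$ and $|J(0,y)|^{-1}$ are at most $e^{q_y}$, and we check the hypothesis of Lemma \ref{lem:newton} at $t=0$. This proves that there is a simple zero $x$ near $y$, and gives a lower bound $e^{-\Os(q_y)}$ for its distance from every other zero. We enclose $\re\mu(x)$ in an interval with endpoints of $\Os(q_y)$ bits, sort these intervals, and check that they are disjoint. Then we have $D$ distinct zeros, hence all of them. Under \eqref{G1}--\eqref{G5} the tests succeed, and $\sum q_y=\Os(D)$ by Proposition \ref{prop:agg}.

The conjugate of a zero $x$ is represented by $x^\dagger=\bar x/\ell(\bar x)\in Z_0$, and $|\ell(\bar x)|=\|x\|/\|x^\dagger\|\ge e^{-\Os(1)}$. Either $x^\dagger=x$, and the solution is real, or the two points are at least $e^{-\Os(q_y)}$ apart. So $\Os(q_y)$ bits decide.

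The affine solution is $\xi=(x_1/x_0,\dots,x_n/x_0)$. The map $\xi\mapsto x$ has Lipschitz constant $e^{\Os(1)}$ on a ball of radius $e^{-\Os(1)}$ around each solution. Hence boxes of suitable radii $e^{-\Os(q_y)}$ around the solutions are disjoint. Let $G$ be the homogenization of $g$. To compute the box and the sign of $g(\xi)$ we double the precision of $x$ until interval arithmetic succeeds. This needs
\[
\Os\bigl(q_y+\log^+|1/x_0|+\log^+|1/G(x)|\bigr)
\]
bits. By Proposition \ref{prop:agg} the sum over all solutions is $\Os(D)$.

If a test fails, or if a run exceeds the time bound, we start again. By Lemma \ref{lem:gp} the expected number of runs is at most two.
\end{proof}

\subsection{Positivity}

\begin{proof}[Proof of Corollary \ref{cor:pos}]
A nonzero real zero of a nonnegative form is a singular point. So $P$ is nonnegative if and only if it is positive definite. After a linear change of coordinates $T$, put $P_m=P(X_0,\dots,X_m,0,\dots,0)$ and $g_m=P_m(X_0,\dots,X_{m-1},1)$. If $P_{m-1}$ is positive definite, then $g_m$ attains its minimum on $\RR^m$. Hence $P_m$ is positive definite if and only if $P_{m-1}$ is, and $g_m>0$ at all real critical points of $g_m$.

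For generic $T$ every $P_m$ is smooth, by Bertini's theorem. The map $\nabla P_m\colon\PP^m\to\PP^m$ is then finite of degree $(d-1)^m$. Its fibre over the generic linear form $X_m$ is reduced and misses the hypersurface $P_m=0$. On this fibre $d\cdot P_m=X_m\partial_mP_m$, so $X_m\ne0$. Thus $\nabla g_m=0$ is a regular system with B\'ezout number $(d-1)^m$, and $g_m$ vanishes at none of its solutions.

These properties are equivalent to
\[
\Res\bigl(\partial_0P_m,\dots,\partial_{m-1}P_m,\ P_m\det(\partial_i\partial_jP_m)_{i,j<m}\bigr)\ne0 .
\]
The left side has degree $e^{\Os(1)}$ in the entries of $T$. So a random integer matrix with entries of $\Os(1)$ bits is invertible and works for all $m$ with probability at least $1/2$. For each $m$ we allow $O(\log n)$ runs of the algorithm of Theorem \ref{thm:main}, and we choose a new $T$ if they all fail.
\end{proof}

\subsection{What remains open}

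The natural goal is $\Os(D)$, and we have not reached it. It would be optimal by Remark \ref{rem:seth}, and the proof above shows that the answer has a certificate that can be checked in that time. The loss occurs in Lemma \ref{lem:disk}, where a single step costs $p$ Taylor coefficients of $p$ bits each.

Regularity is used in an essential way, through Proposition \ref{prop:agg}, and we claim nothing for singular systems. For dense systems in a fixed number of unknowns the factor $N^{O(1)}$ dominates, and the theorem gives no improvement. Finally, in contrast to Sturm's method, ours depends on integer coefficients and on complex analysis.

\section{Historical remarks}\label{sec:hist}

\subsection{Elimination}

Hermite \cite{Her} extended Sturm's theorem to simultaneous equations in 1852. The polynomials $\chi,\psi_j$ of Section \ref{sec:extra} go back to Kronecker. Computing them by Newton's iteration on power series is the basis of the solver of Giusti, Lecerf and Salvy \cite{GLS}. Its bit-complexity was studied by Gim\'enez and Matera \cite{GM}, and that of a homotopy variant by Safey El Din and Schost \cite{SS}. The latter is the closest predecessor of Theorem \ref{thm:extra}: there all $D$ sheets are expanded, and the eliminant is recovered by exact rational reconstruction. Brand and Sagraloff \cite{BS} isolate all solutions by projections, under weaker hypotheses than ours. They point to the cubic cost of finding the roots of the eliminant as a likely limit for methods of that kind.

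\subsection{Separation bounds}

That not all roots can be badly separated at once is the content of the bounds of Mahler and Davenport. Emiris, Mourrain and Tsigaridas \cite{EMT} extended them to systems. Proposition \ref{prop:agg} applies the same principle to Jacobians.

\subsection{Numerical methods}

Shub and Smale \cite{ShS} bounded the cost of following a homotopy path by a power of the condition number. Random perturbations as a means to control it are familiar from the work on Smale's 17th problem, for example \cite{BC}. Cucker, Krick, Malajovich and Wschebor \cite{CKMW} count real zeros on a grid, again at a cost governed by a condition number.

Certified Taylor predictors are used by van der Hoeven \cite{vdH}, who also proposes to follow a cluster of paths through its symmetric functions, and by Guillemot and Lairez \cite{GL}. Extrapolating to the end of a singular path is the endgame of Morgan, Sommese and Wampler \cite{MSW}; see \cite{KKZ} for recent work. The recursion in Lemma \ref{lem:pade} is that of Beckermann and Labahn \cite{BL}, with Blaschke--Potapov factors in place of Gaussian pivots. Related superfast interpolation algorithms appear in \cite{OP}.

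\end{document}
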